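\documentclass[11pt, a4paper]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\half}{\tfrac12}
\newcommand{\conv}{\mathrm{conv}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\renewenvironment{proof}[1][] {\noindent{\bf Proof#1. }}{\hspace*{\fill}$\square$\medskip\par}

\begin{document}

\vglue20pt
\centerline{\huge\bf High resolution vector quantization}
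\medskip
\centerline{\huge\bf problems without periodic solutions}
\bigskip\bigskip\bigskip

{\leftskip=1truecm \rightskip=1truecm \baselineskip=15pt \small
\noindent{\slshape\bfseries Summary.}
We show that optimal high resolution quantizers need not crystallize. In every dimension $d\ge25$ there is a norm, together with a continuous Orlicz function as close as we please to a given power, for which no periodic point set is optimal. The same holds for worst case distortion: there is a centrally symmetric convex polytope none of whose thinnest coverings by translates is periodic, and it is undecidable whether the covering constant of a polytopal norm takes a given value. For exact power distortions, including the mean squared error, the period needed for optimality is unbounded over the norms of a fixed $\IR^d$.
\bigskip

}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

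\section{Introduction}

Let $E=(\IR^d,\|\cdot\|)$ be a normed space with distance $d(\cdot,\cdot)$, and let $\vphi:[0,\infty)\to[0,\infty)$ be continuous and increasing with $\vphi(0)=0$. In the quantization problem one approximates a random vector $X$ by the nearest point of a codebook with $N$ elements. The error is measured in the Orlicz norm of $\vphi$, and $\vphi(t)=t^p$ gives the classical setting of \cite{Zad82,GraLu00}.

Dereich and Vormoor \cite{DV10} determined the asymptotics of the minimal error as $N\to\infty$. Their formula separates the law of $X$ from the geometry of $E$. The geometry enters only through the function
\begin{align}\label{eq-g}
g(\eta)=\inf_{N\ge1}\ \inf_{|\cC|\le N}\IE\,\vphi\bigl((N/\eta)^{1/d}\,d(U,\cC)\bigr),\qquad\eta>0,
\end{align}
where $U$ is uniform on $[0,1)^d$. This function is convex and decreasing \cite[Theorem 2.1]{DV10}. It is the least mean distortion that can be achieved with $\eta$ points per unit volume, and the main structural question of the theory is which point sets achieve it.

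We call $\Lam\subset\IR^d$ \emph{periodic} if it is a finite union of translates of a lattice of full rank. The least number of translates needed is its \emph{order}, and its \emph{density} is its number of points per unit volume. We write $D(\Lam)$ for the spatial mean of $\vphi(d(\cdot,\Lam))$. A periodic set of density $\eta$ is \emph{optimal} if $D(\Lam)=g(\eta)$. The infimum of $D$ over such sets always equals $g(\eta)$ (Lemma~\ref{le-g}), so the issue is whether it is attained.

The function $g$ is computed in \cite{DV10} for the supremum norm and for the Euclidean plane, and in both cases a lattice is optimal. The planar case rests on the moment theorem of Fejes T\'oth \cite{Fej72}. Gersho \cite{Ger79} conjectured that optimal quantizers have congruent cells in every dimension, and his conjecture is commonly read as a crystallization conjecture. In Euclidean $3$-space the body centered cubic lattice is optimal among lattices \cite{BaSl83,BCR26,Luo26} and stable under small deformations \cite{AyIa26}. Its global optimality is open.

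For general shapes, non-periodicity is a known phenomenon. Aperiodic sets of Wang tiles \cite{Ber66} give lattice models without periodic ground states \cite{Rad85}, and there are single sets that tile by translations only aperiodically \cite{GrTa24}; see also \cite{DeLa26} for undecidability. These sets are far from convex. By the theorem of Venkov and McMullen \cite{McM80}, a convex body that tiles by translations also tiles by a lattice. So they do not yield norms, and one might hope that convexity of the unit ball enforces crystallization. We show that it does not.

\begin{theo}\label{th1}
Let $d\ge25$ and $\eta>0$. For every sufficiently small $\eps>0$ there is a polytopal norm on $\IR^d$ with the following property. If
\begin{align}\label{eq-plateau}
\vphi(s)<\vphi(1)=\vphi(1+\eps)<\vphi(t)\qquad\text{for all }s<1,\ t>1+\eps,
\end{align}
then
$$
g(\eta)=\vphi(1)-\eta\int_{\IR^d}\bigl(\vphi(1)-\vphi(\|z\|)\bigr)_+\,dz,
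$$
and no periodic set of density $\eta$ is optimal.
\end{theo}

\begin{example}
Take $\vphi(t)=t^2$ for $t\le1$, $\vphi(t)=1$ for $1\le t\le1+\eps$, and $\vphi(t)=(t-\eps)^2$ for $t\ge1+\eps$. Multiply $\vphi$ by the constant that makes $g(\eta)=1$. By \cite[Theorem 1.1]{DV10}, the minimal Orlicz error of $U$ is then asymptotic to $(\eta/N)^{1/d}$. Codebooks obtained by shrinking a fixed periodic set always give a strictly larger constant.
\end{example}

Without the short plateau we can exclude every prescribed period.

\begin{theo}\label{th2}
Let $d\ge25$, $\eta>0$ and $M\in\IN$. Suppose that $\vphi$ is strictly increasing, and continuously differentiable near $1$ with $\vphi'(1)>0$. Then there is a polytopal norm on $\IR^d$ for which no periodic set of density $\eta$ and order at most $M$ is optimal. For $\vphi(t)=t^p$, $p>0$, this holds for all densities at once.
\end{theo}

Our last result concerns the worst case error, that is $p=\infty$. Let $K$ be the unit ball, and let $\vartheta(K)$ be the infimum of the densities of periodic sets $\Lam$ with $K+\Lam=\IR^d$. Non-periodic coverings have no smaller density, and the minimal worst case error of $U$ is asymptotic to $(\vartheta(K)/N)^{1/d}$, see \cite[Section 10]{GraLu00}. In the plane $\vartheta(K)$ is attained by a lattice for every norm \cite{Fej50}. That proof uses inscribed hexagons, and it was known not to extend to $d\ge3$ \cite{XuZo14}.

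\begin{theo}\label{th3}
From a finite set $\cW$ of Wang tiles one can compute a dimension $d$ and a rational polytope $K=-K\subset\IR^d$ such that $\vartheta(K)\ge\frac{200}{201}$ and
\begin{enumerate}
\item $\vartheta(K)=\frac{200}{201}$ if and only if $\cW$ tiles the plane;
\item there is a periodic covering by $K$ of density $\frac{200}{201}$ if and only if $\cW$ tiles the plane periodically.
\end{enumerate}
In every dimension $d\ge25$ there is a centrally symmetric convex polytope with no periodic thinnest covering by translates. No algorithm decides, given a rational polytope $K=-K$, whether $\vartheta(K)=\frac{200}{201}$.
\end{theo}

\begin{remark}
\begin{itemize}
\item Theorem \ref{th3} also gives convex Orlicz functions without periodic solutions. If $\vphi$ vanishes exactly on $[0,1]$, for instance $\vphi(t)=(t-1)_+$, and $\cW$ is aperiodic, then $g(\frac{200}{201})=0$ and no periodic set attains this value.
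\item In Theorem \ref{th2} the norm depends on $M$. We have not been able to exclude all periods with a single norm when $\vphi$ is exactly a finite power. Nothing here bears on the Euclidean norm.
\end{itemize}
\end{remark}

The proofs share one mechanism. The codepoints are arranged in parallel rows, and each row can slide along itself, so it has a phase in $\IT=\IR/\IZ$. A convex modification of one facet of the unit ball confines the phase difference of two neighboring rows to an arc. Each such condition is convex on its own. On the circle, however, many arcs can intersect in an arbitrary finite set, and this is enough to simulate Wang tiles. The idea of building ground states from tilings goes back to \cite{Rad85}.

The article is organized as follows. Section \ref{sec2} rewrites the distortion as the sphere bound plus a non-negative excess. Section \ref{sec3} reduces Wang tilings to a problem about phases. Section \ref{sec4} describes the tilings by a prism, and perturbations of this prism give Theorems \ref{th1} and \ref{th2} in Sections \ref{sec5} and \ref{sec6}. The last two sections treat coverings and depend only on Section \ref{sec3}. We write $t_+=\max(t,0)$ and $[n]=\{1,\dots,n\}$.

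\section{First estimates}\label{sec2}

A set $\Lam\subset\IR^d$ is \emph{regular} if it has boundedly many points in each unit cube, $d(\cdot,\Lam)$ is bounded, and $R^{-d}|\Lam\cap[0,R)^d|$ converges as $R\to\infty$. The limit is its density. For a bounded function $H$ put
$$
\langle H\rangle=\limsup_{R\to\infty}R^{-d}\int_{[0,R)^d}H,
$$
so that $D(\Lam)=\langle\vphi(d(\cdot,\Lam))\rangle$.

\begin{lemma}\label{le-g}
One has $g(\eta)\le D(\Lam)$ for every regular set of density $\eta$, and $g(\eta)$ is the infimum of $D$ over the periodic sets of density $\eta$.
\end{lemma}

\begin{proof}
The points of $\Lam$ within a fixed large distance of $[0,R)^d$ form a codebook for this cube with $N=(\eta+o(1))R^d$ elements. By (\ref{eq-g}) its mean distortion is at least $g(N/R^d)$, and $g$ is continuous. Conversely, repeat an $N$-point codebook for a cube of volume $N/\eta$ periodically, adding points if some coincide. This does not increase the distortion.
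\end{proof}

For $v\in\IR^d$ let $u_v(z)=(\vphi(1)-\vphi(\|z-v\|))_+$. The \emph{excess} of $\Lam$ is the function
$$
H_\Lam=\Bigl(\sum_{v\in\Lam}u_v-\max_{v\in\Lam}u_v\Bigr)+\bigl(\vphi(d(\cdot,\Lam))-\vphi(1)\bigr)_+ .
$$
Both terms are non-negative. The first measures overlaps of unit balls and is at least $\min(u_v,u_{v'})$ for any $v\ne v'$ in $\Lam$. The second measures holes. Since $\vphi(d(\cdot,\Lam))=\vphi(1)-\sum_vu_v+H_\Lam$, every regular set of density $\eta$ satisfies
\begin{align}\label{eq-excess}
D(\Lam)=\vphi(1)-\eta\int u_0+\langle H_\Lam\rangle .
\end{align}

\section{The phase problem}\label{sec3}

We regard a set of Wang tiles as a finite set $\cW$ with two non-empty relations, which list the admissible horizontal and vertical neighbors. Jeandel and Rao \cite{JeRa21} found a set of $11$ tiles that tiles the plane, but not periodically. Berger \cite{Ber66} proved that it is undecidable whether a given set tiles the plane.

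The elements of $\cW\times\IZ/4\IZ$ are called \emph{colors}. For $e\in\{0,1\}^3\setminus\{0\}$ let $R_e$ consist of the pairs of colors $((t,\nu),(t',\nu+e_1+e_2+e_3))$. Here $(t,t')$ has to be horizontally admissible if $e=(1,0,0)$ and vertically admissible if $e=(0,1,0)$, and is arbitrary otherwise. The two colors of such a pair are always distinct.

Let $q\ge4|\cW|$ be a prime. By the theorem of Bose and Chowla \cite{BoCh62}, there are $q$ integers in $[1,q^3-1]$ whose sums of three, repetitions allowed, are distinct. Hence, if $L=2^r>3q^3$, there is a map $\kappa$ from the colors to $L^{-1}\IZ/\IZ$ such that
\begin{align}\label{eq-sidon}
\kappa(a)+\kappa(a')+\kappa(a'')\ \text{ determines the multiset }\{a,a',a''\}.
\end{align}
Put $S_e=\{\kappa(a')-\kappa(a):(a,a')\in R_e\}\subset\IT$ and $S_0=\{0\}$.

Let $n=r+3$ and $\Gamma=\IZ^{1+n}$, with elements $b=(b_0,\dots,b_n)$. For $J\subset[n]$ let $\gamma_J\in\Gamma$ be the indicator vector of $\{0\}\cup J$. Define homomorphisms $\pi:\Gamma\to\IZ^3$ and $\psi:\Gamma\to\IT$ by
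$$
\pi(b)=(b_1,b_2,b_3),\qquad \psi(b)=\frac{b_0}{2L}+\sum_{j=4}^n2^{3-j}\,b_j .
$$
The set $\psi(\gamma_J)+S_{\pi(\gamma_J)}$ consists of odd multiples of $\frac1{2L}$. Let
$$
I_J=[\alpha_J,\beta_J]\subset\bigl[\tfrac1{2L},1-\tfrac1{2L}\bigr]
$$
be the convex hull of its representatives in $(0,1)$. In particular, $I_\emptyset=\{\frac1{2L}\}$.

\begin{defi}
A map $\om:\Gamma\to\IT$ is a \emph{solution} if
$$
\om(b+\gamma_J)-\om(b)\in I_J\pmod 1\qquad\text{for all }b\in\Gamma,\ J\subset[n].
$$
It is \emph{periodic} if these increments are invariant under a subgroup of finite index.
\end{defi}

\begin{propo}\label{pr-phase}
A solution exists if and only if $\cW$ tiles the plane, and a periodic solution exists if and only if $\cW$ tiles it periodically. All increments of a solution lie in $(2L)^{-1}\IZ/\IZ$.
\end{propo}

\begin{proof}
We first show that the solutions are the maps $\om=\psi+Y\circ\pi$ with
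\begin{align}\label{eq-Y}
Y(b+e)-Y(b)\in S_e\qquad\text{for }b\in\IZ^3,\ e\in\{0,1\}^3 .
\end{align}
Such maps are clearly solutions. Conversely, let $\om$ be a solution. The vectors $\gamma_J$ with $\pi(\gamma_J)=0$ generate the kernel of $\pi$, and for them $I_J=\{\psi(\gamma_J)\}$. Thus $\om-\psi=Y\circ\pi$ for some $Y$.

Suppose that $\Delta=Y(b+e)-Y(b)\notin S_e$. Then $\Delta$ lies in an open arc between cyclically consecutive points of $S_e$. This arc contains an odd multiple of $\frac1{2L}$, which we can write as $-\psi(\gamma_J)$ with $\pi(\gamma_J)=e$. Shifted by $\psi(\gamma_J)$, the arc becomes the complement of $I_J$. So $\Delta+\psi(\gamma_J)\notin I_J$, a contradiction. This proves the claim and the last assertion.

A tiling $t:\IZ^2\to\cW$ gives the map $Y(b)=\kappa(t(b_1,b_2),b_1+b_2+b_3)$. It satisfies (\ref{eq-Y}) and is periodic if $t$ is.

Now let $Y$ satisfy (\ref{eq-Y}). Triangulate $\IR^3$ by the integer translates of the six simplices $\{0\le x_i\le x_j\le x_k\le1\}$. Every edge has the form $(b,b+e)$ with $e\in\{0,1\}^3\setminus\{0\}$. By (\ref{eq-sidon}) it has a unique \emph{label} $(a,a')\in R_e$ with $Y(b+e)-Y(b)=\kappa(a')-\kappa(a)$.

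Consider a triangle $b$, $b+e$, $b+e+e'$. Let $(a,a')$ and $(c,c')$ be the labels of its first two edges, and $(f,f')$ that of the third. Then $\{a',c',f\}=\{a,c,f'\}$ as multisets. Since the two colors of a label differ, one of the following holds:
$$
(+)\quad a'=c,\ f=a,\ f'=c',\qquad\qquad(-)\quad a'=f',\ c'=a,\ f=c .
$$
In case $(+)$ color the vertices by $a,a',c'$. Then each label lists the colors of the endpoints in order, and $Y=\mathrm{const}+\kappa(\text{color})$ on the triangle. In case $(-)$ color them by $a',a,c$. Then each label lists them in reverse order, and $Y=\mathrm{const}-\kappa(\text{color})$.

Suppose that a tetrahedron has a face of sign $+$ and a face of sign $-$, possibly the same face. Let $(a,a')$ label a common edge, and let the remaining vertices have colors $c,f\notin\{a,a'\}$. The values of $Y$ at these two vertices differ by $\kappa(c)+\kappa(f)-\kappa(a)-\kappa(a')$. This difference must have the form $\kappa(h')-\kappa(h)$. Then $\{c,f,h\}=\{a,a',h'\}$, which is impossible because $a\ne a'$.

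Any two tetrahedra are joined by a chain in which neighbors share a face, so all triangles have the same sign. Vertex links are connected, so the colors of the triangles fit together to a coloring $b\mapsto a_b$ of $\IZ^3$. Either $b\mapsto a_b$ or $b\mapsto a_{-b}$ obeys all the relations $R_e$, and its restriction to $b_3=0$ is a tiling. The coloring is read off from the increments of $Y$, so it is periodic if they are.
\end{proof}

For the set of Jeandel and Rao we may take $q=47$ and any $r\ge19$. So for every $n\ge22$ there is a phase problem that has a solution but no periodic solution.

In the sequel we use that $\gamma_\emptyset,\gamma_{\{1\}},\dots,\gamma_{\{n\}}$ is a basis of $\Gamma$, and that $\gamma_J=\gamma_\emptyset+\sum_{j\in J}(\gamma_{\{j\}}-\gamma_\emptyset)$. Thus
\begin{align}\label{eq-rel}
\text{the relations among the }\gamma_J\text{ follow from those of length at most }2n+2.
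\end{align}

\section{Tilings by a prism}\label{sec4}

In Sections \ref{sec4} to \ref{sec6} we put $n=d-2$ and $k=n+1$, and fix a phase problem with a solution but no periodic solution.

We identify $\Gamma$ with the lattice $A_k^*\subset\IR^k$. This lattice is generated by the orthogonal projections of the unit vectors of $\IR^{k+1}$ onto the hyperplane of zero sum, and we use $k$ of them as a basis. Its Voronoi cell $P$ is the permutohedron, and we recall the following facts (see \cite[Chapter 21]{CoSl99}).

The facet vectors $w$ are the projections of the indicator vectors of the proper non-empty subsets of the $k+1$ coordinates. In particular, each $\gamma_J$ is one. The facet $F_w=P\cap(P+w)$ is symmetric about $w/2$ and lies in $\{\ell_w=1\}$, where $\ell_w(y)=2\langle y,w\rangle/|w|^2$. No other lattice translate meets $P$. Adjacent facets belong to nested subsets, so their normals have a positive inner product. Hence all dihedral angles of $P$ lie in $(\pi/2,\pi)$.

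Let $\Pi=P\times[-\frac12,\frac12]\subset\IR^d$, with points written as $(y,x)$. A dilation of the norm only changes $\eta$, so we assume $\eta=1/\mathrm{vol}(\Pi)$. For $\om:\Gamma\to\IT$ put
$$
\Lam_\om=\{(b,x):b\in\Gamma,\ x\equiv\om(b)\bmod1\}.
$$
This set is regular with density $\eta$, and $\Pi+\Lam_\om$ is a tiling. In a tiling $\Pi+\Lam$, a \emph{contact of type $J$ and offset $z$} is a pair $v,v'\in\Lam$ with $v'-v=(\gamma_J,z)$ and $|z|<1$.

\begin{lemma}\label{le-prism}
Let $\Pi+\Lam$ be a tiling. Every slice $x=\mathrm{const}$ that contains no end face of a tile is a translate of the tiling $P+\Gamma$. Moreover, either there is a contact of offset $0$, or $\Lam$ is a translate of some $\Lam_\om$.
\end{lemma}

\begin{proof}
The slice is a tiling by translates of $P$. Suppose that two facets overlap without coinciding. Then a $(k-2)$-dimensional piece of a ridge lies in the relative interior of a facet. Around a generic point of that piece, the angles of the tiles add up to $2\pi$. One of them is $\pi$, at least one is a dihedral angle, and each is of one of these two kinds. This is impossible, since one dihedral angle is less than $\pi$ and two exceed $\pi$. So the slice is facet to facet, and hence a translate of $P+\Gamma$.

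The class of this translate in $\IR^k/\Gamma$ is constant along the $x$-range of any tile. If every $x$ is interior to the range of some tile, the class is constant, and $\Lam$ is a translate of some $\Lam_\om$. Otherwise some $x_0$ is interior to no range. Then the tiles ending at $x_0$ fill the slab $x_0-1\le x\le x_0$, and their contacts have offset $0$.
\end{proof}

\section{Distortions with a plateau}\label{sec5}

For $w=\gamma_J$ and $I_J=[\alpha,\beta]$, put $h_w=2/(1-\alpha+\beta)$ and $x_w=(\beta h_w-1)/2\in(-\frac12,\frac12)$. Let $K_\eps$ be the convex hull of $\Pi$ and the points
$$
\pm\bigl((1+\eps h_w)\,w/2,\ x_w\bigr),\qquad w=\gamma_J,\ J\subset[n].
$$
For small $\eps$, it is the union of $\Pi$ and of flat pyramids over the facets $\pm(F_w\times[-\frac12,\frac12])$. The pyramid over the facet with normal $w$ is given by $1\le\ell_w\le1+\eps b_w$. Here $b_w$ is a continuous function of the foot point on the facet. It does not depend on $\eps$ and vanishes on the boundary of the facet. Our choice of the apex gives
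\begin{align}\label{eq-tent}
b_w\Bigl(\frac w2,\frac z2\Bigr)=\min\Bigl\{\frac{1-z}{1-\alpha},\frac{1+z}\beta\Bigr\},
\end{align}
and this exceeds $1$ if and only if $\beta-1<z<\alpha$.

We use the norm with unit ball $K_\eps/(1+\eps)$. Call $\Lam$ \emph{admissible} if
\begin{align}\label{eq-adm}
K_\eps+\Lam=\IR^d\qquad\text{and}\qquad\tfrac{1+\eps}2\,(v'-v)\notin\mathrm{int}\,K_\eps\ \text{ for all }v\ne v'\text{ in }\Lam .
\end{align}
This says that the balls of radius $1+\eps$ cover and the balls of radius $1$ pack. Under (\ref{eq-plateau}), it is equivalent to $H_\Lam=0$ almost everywhere.

\begin{propo}\label{pr-up1}
If $\om$ is a solution and $\eps$ is small, then $\Lam_\om$ is admissible.
\end{propo}

\begin{proof}
The covering property follows from $K_\eps\supset\Pi$. Let $v'-v=(b,z)$. If $b=0$, then $|z|\ge1$, whereas $|x|\le\frac12$ on $K_\eps$. If $b\ne0$ is not a facet vector, then $b/2$ has distance bounded below from $P$. If $b$ is a facet vector other than the $\pm\gamma_J$, then $\ell_b\le1$ on $K_\eps$. In all three cases (\ref{eq-adm}) holds.

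If $b=\gamma_J$, then $z\in I_J+\IZ$. So neither $z$ nor $(1+\eps)z$ lies in $(\beta_J-1,\alpha_J)$, and (\ref{eq-adm}) follows from (\ref{eq-tent}). The case $b=-\gamma_J$ is symmetric.
\end{proof}

\begin{propo}\label{pr-lim}
Let $\eps_j\to0$, and let $\Lam_j\ni0$ be admissible for $\eps_j$. Then a subsequence converges locally to $\Lam_\om$ for some solution $\om$.
\end{propo}

\begin{proof}
The sets are uniformly separated, so a subsequence converges locally to a set $\Lam$. By (\ref{eq-adm}), $\Pi+\Lam$ is a tiling. Suppose that it has a contact $v,v'$ of type $J$ with offset $z\in(\beta_J-1,\alpha_J)$. Let $w=\gamma_J$, let $v_j\to v$ and $v_j'\to v'$ be points of $\Lam_j$, and write $\ell_w(v_j'-v_j)=2+s_j$.

Fix $t>0$. Choose a point in the relative interior of the common face of the two tiles, so close to the boundary of $F_w$ that the two pyramid functions add up to less than $t$ there. For large $j$, a fixed neighborhood of this point meets only the translates of $K_{\eps_j}$ at $v_j$ and $v_j'$. They have to cover the normal line through the point, so $s_j\le t\eps_j$. On the other hand, the packing condition gives
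$$
(1+\eps_j)(1+s_j/2)\ge1+\eps_j\bigl(b_w(w/2,z/2)+o(1)\bigr).
$$
Thus $b_w(w/2,z/2)\le1+t/2$ for every $t>0$, which contradicts (\ref{eq-tent}).

In particular, there is no contact of offset $0$, and $\Lam=\Lam_\om$ by Lemma \ref{le-prism}. If $\tau\in(0,1)$ represents $\om(b+\gamma_J)-\om(b)$, then both $\tau$ and $\tau-1$ are offsets of contacts of type $J$. Hence $\tau\ge\alpha_J$ and $\tau-1\le\beta_J-1$.
\end{proof}

\begin{proof}[ of Theorem \ref{th1}]
The formula for $g(\eta)$ follows from Lemma \ref{le-g}, equation (\ref{eq-excess}) and Proposition \ref{pr-up1}. An optimal periodic set therefore has zero excess, so it is admissible. It remains to show that for small $\eps$ no admissible set is periodic.

Fix $R$ much larger than $n\,\mathrm{diam}\,\Pi$, and $t$ much smaller than $1/n$ times the minimal distance in $\Gamma\times(2L)^{-1}\IZ$. By Proposition \ref{pr-lim}, the following holds for small $\eps$. For every admissible $\Lam$ and every $v\in\Lam$ there is a solution $\om_v$ with $\om_v(0)=0$ such that, in the ball of radius $R$, the points of $\Lam-v$ and of $\Lam_{\om_v}$ can be matched with errors less than $t$.

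Let $s(v)$ be the point of $\Lam$ close to $v+(0,1)$. Let $\tau_J(v)\in I_J$ represent $\om_v(\gamma_J)$, and let $f_J(v)$ be the point of $\Lam$ close to $v+(\gamma_J,\tau_J(v))$. By Proposition \ref{pr-phase}, $\tau_J(v)$ is a multiple of $\frac1{2L}$, so it is determined by $\Lam-v$.

The following facts can each be checked in a single ball, by comparison with $\Lam_{\om_v}$.
\begin{itemize}
\item The maps $s$ and $f_J$ are bijections of $\Lam$, with $sf_J=f_Js$ and $\tau_J\circ s=\tau_J$.
\item Take a word of length at most $2n+2$ in the $f_J^{\pm1}$ whose vectors $\pm\gamma_J$ add up to zero. It maps each $v$ into its own $s$-orbit, and the signed sum of the $\tau_J$ along the way is an integer.
\end{itemize}
By (\ref{eq-rel}), $\Gamma$ acts on the set of $s$-orbits, with $\gamma_J$ acting as $f_J$. Fix an orbit $o$. Summing the $\tau_J$ along paths from $o$ gives a well defined map $\om:\Gamma\to\IT$ with $\om(b+\gamma_J)-\om(b)=\tau_J(b\cdot o)$. This is a solution.

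If $\Lam$ is periodic, its periods commute with $s$ and $f_J$ and preserve $\tau_J$. There are finitely many $s$-orbits modulo periods, and a subgroup of finite index in $\Gamma$ acts trivially on this finite set. So $\om$ is periodic, a contradiction.
\end{proof}

\section{The classical setting}\label{sec6}

Without a plateau, every modification of $\Pi$ creates some excess, and the points can move in order to reduce it. We therefore cut off very small caps, for which the gain from such movements is of lower order.

For $w=\gamma_J$ and $I_J=[\alpha,\beta]$, choose a linear form $\theta_w$ on $\IR^k$ with $\theta_w(w)=0$ whose maximum on $F_w$ equals $1$ and is attained at a single vertex. For $\rho>0$ define the convex functions
$$
c_w(x)=\max\Bigl\{0,\ x-\frac\beta2,\ -x-\frac{1-\alpha}2\Bigr\},\qquad
\chi_w(y,x)=\Bigl(c_w(x)-\frac{1-|\theta_w(y)|}\rho\Bigr)_+ .
$$
The unit ball is now
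$$
K_\eps=\bigl\{\zeta\in\Pi:\ \ell_w(\pm\zeta)+\eps\chi_w(\pm\zeta)\le1\text{ for both signs and all }w=\gamma_J\bigr\},
$$
where $\ell_w(y,x)=\ell_w(y)$. We fix $\rho$ first and let $\eps\to0$ afterwards.

Consider a contact of type $J$ and offset $z$, with its first tile centered at $0$. On the common face the two tiles have the cap functions $\chi=\chi_w(y,x)$ and $\chi'=\chi_w(y,z-x)$. Let $\sigma$ be $|w|/8$ times the surface measure. For small $\rho$ the caps lie within the cones of $F_w$ at two opposite vertices. So by scaling,
$$
\int_{F_w\times[-\frac12,\frac12]}\chi_w^2\,d\sigma=A_w\,\rho^{k-1},\qquad
\int_{\text{common face}}\chi\chi'\,d\sigma=B_w(z)\,\rho^{k-1},
$$
where $A_w$ and $B_w$ do not depend on $\rho$. The function $B_w$ is continuous and vanishes for $|z|\ge1$. On any common face, $\chi+\chi'$ vanishes outside a fraction $C\rho^{k-1}$ of the area, for a constant $C$.

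We have $B_w(z)>0$ if and only if $c_w(x)\,c_w(z-x)>0$ for some $x$ with $|x|,|z-x|<\frac12$. Inspection of $c_w$ gives
\begin{align}\label{eq-B}
B_w=0\ \text{ on }I_J\cup(I_J-1),\qquad B_w>0\ \text{ on }(-1,\alpha-1)\cup\{0\}\cup(\beta,1).
\end{align}
Put $A=2\sum_JA_{\gamma_J}$. For a periodic tiling $\Pi+\Lam$, let $B(\Lam)$ be the sum of $B_{\gamma_J}(z)$ over the contacts in one period, divided by the number of tiles in that period.

\begin{lemma}\label{le-B}
There is $c(M)>0$ with $B(\Lam)\ge c(M)$ for all periodic tilings of order at most $M$.
\end{lemma}

\begin{proof}
By Mahler's compactness theorem, the tilings with $m\le M$ tiles per period form a compact family modulo translations. The function $B$ is continuous on it, since by Lemma \ref{le-prism} the $y$-coordinates of tiles with overlapping $x$-ranges differ by elements of $\Gamma$.

Suppose that $B(\Lam)=0$. By (\ref{eq-B}) and Lemma \ref{le-prism}, $\Lam$ is a translate of $\Lam_\om$ for a solution $\om$. The periods of $\Lam$ project onto a subgroup of finite index in $\Gamma$, and this subgroup preserves the increments of $\om$. So $\om$ is periodic, a contradiction.
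\end{proof}

Next we compute the excess along a normal line. Put $s=\ell_w-1$, and note that $\chi_w$ is constant along normal lines. Since $\chi_w$ is Lipschitz, near an interior point of the facet we have
$$
\|\zeta\|-1=(s+\eps\chi)\,(1+\mathcal O(\eps)).
$$
Let $v,v'$ be close to a contact, with $\ell_w(v'-v)=2+s_0$, and put $G=s_0+\eps(\chi+\chi')$. If $G>0$, the two unit balls leave a gap of length $G$ in the coordinate $s$. If $G<0$, they overlap in length $|G|$. In both cases the excess is a tent function of height $\vphi'(1)|G|/2$, up to a factor $1+o(1)$ as $s_0,\eps\to0$. Its integral in $s$ is $(1+o(1))\vphi'(1)G^2/4$. So the part of $\int H_\Lam$ that lies over an interior piece of the common face is
\begin{align}\label{eq-line}
(1+o(1))\,\vphi'(1)\int G^2\,d\sigma .
\end{align}

\begin{propo}\label{pr-up2}
If $\om$ is a solution, then $\langle H_{\Lam_\om}\rangle\le(1+o(1))\,\eta\,\vphi'(1)\,A\,\rho^{k-1}\eps^2$.
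\end{propo}

\begin{proof}
Since $K_\eps\subset\Pi$, there are no overlaps. The excess is $\mathcal O(\eps)$, and it vanishes beyond distance $\mathcal O(\eps)$ from the common faces of contacts. Points within $\sqrt\eps$ of the boundaries of these faces contribute $o(\eps^2)$ per tile. Elsewhere (\ref{eq-line}) applies with $s_0=0$, and $\chi\chi'=0$ by (\ref{eq-B}).
\end{proof}

\begin{propo}\label{pr-low2}
Let $\Lam_\eps$ be periodic sets of density $\eta$ and order at most $M$. Then
$$
\liminf_{\eps\to0}\eps^{-2}\langle H_{\Lam_\eps}\rangle\ge\eta\,\vphi'(1)\,(1-C\rho^{k-1})\,(A+2c(M))\,\rho^{k-1}.
$$
\end{propo}

\begin{proof}
We pass to a sequence realizing the lower limit, and we may assume $\langle H_{\Lam_\eps}\rangle\to0$. Let $v\ne v'$ be points of $\Lam_\eps$. The sum of $\min(u_{v+\lambda},u_{v'+\lambda})$ over all periods $\lambda$ is at most $2H_{\Lam_\eps}$. Thus
$$
\langle H_{\Lam_\eps}\rangle\ge\frac\eta{2M}\int\min(u_v,u_{v'}).
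$$
So the sets are uniformly separated. By Mahler's theorem we may assume that they converge, together with their lattices, to a periodic set $\Lam$ of density $\eta$ and order at most $M$. By the same inequality $\Pi+\Lam$ is a packing, and hence a tiling.

Apply (\ref{eq-line}) to compact subsets of the interiors of the common faces of $\Lam$, and let these subsets exhaust the faces. The number $s_0$ is constant on each face, and the cap functions converge uniformly. So each contact contributes to the lower limit of $\eps^{-2}\int H_{\Lam_\eps}$ at least
$$
\vphi'(1)\,\inf_{s\in\IR}\int(s+\chi+\chi')^2\,d\sigma\ \ge\ \vphi'(1)\,(1-C\rho^{k-1})\int(\chi+\chi')^2\,d\sigma .
$$
The last step is the Cauchy--Schwarz inequality on the support of $\chi+\chi'$. By Lemma \ref{le-prism}, the common faces partition the facets with normals $\pm\gamma_J$. Summing over one period gives $(A+2B(\Lam))\rho^{k-1}$ per tile for the last integral, and Lemma \ref{le-B} concludes the proof.
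\end{proof}

\begin{proof}[ of Theorem \ref{th2}]
Choose $\rho$ so small that $(1-C\rho^{k-1})(A+2c(M))>A$. By Propositions \ref{pr-up2} and \ref{pr-low2} and by (\ref{eq-excess}), for small $\eps$ every periodic set $\Lam$ of density $\eta$ and order at most $M$ satisfies $D(\Lam)>D(\Lam_\om)\ge g(\eta)$. For $\vphi(t)=t^p$, optimality is invariant under dilations.
\end{proof}

\section{Coverings: the lower bound}\label{sec7}

From now on $\cW$ is arbitrary and $d=n+3$. We write points as $(t,q)$ and call $t$ the \emph{height}. Here $q=(u,y,x)\in\IR\times\IR^n\times\IR$. Let $Q=[-\frac12,\frac12]^{n+2}$ and $\delta=\frac1{200}$. For a polytope $W\subset Q\cap\{|u|\le\frac14\}$, to be chosen in Section \ref{sec8}, put
$$
K=\conv\Bigl(\bigl([-\half,\half]\times Q\bigr)\cup\pm\bigl(\{\half+\delta\}\times W\bigr)\Bigr).
$$
Then
$$
K=\bigl\{(t,q):q\in Q,\ -\half-\delta h(-q)\le t\le\half+\delta h(q)\bigr\},
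$$
where $h$ is the least concave function on $Q$ that dominates the indicator of $W$. It is continuous and satisfies
\begin{align}\label{eq-h}
0\le h\le1,\qquad\{h=1\}=W,\qquad h(u,y,x)\le4\bigl(\half-|u|\bigr).
\end{align}

Let $K+\Lam$ be a locally finite covering. The \emph{footprint} of $v=(t_v,q_v)\in\Lam$ is $Q_v=q_v+Q$. A coordinate value is \emph{generic} if no footprint has a facet at that value. For $q$ with generic coordinates, order the points $v$ with $q\in Q_v$ by height, breaking ties lexicographically. Let $G(v,q)$ be the difference in height from $v$ to its successor. Clearly $0\le G\le1+2\delta$. We call the covering \emph{perfect} if all these gaps equal $1+\delta$.

\begin{propo}\label{pr-low3}
One has $\vartheta(K)\ge1/(1+\delta)$. A periodic covering of density $1/(1+\delta)$ is perfect. If $\vartheta(K)=1/(1+\delta)$, then a perfect covering exists.
\end{propo}

\begin{proof}
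Let $\Lam$ be periodic, with $m$ points in a period of volume $V$. We integrate over the pairs $(v,q)$ with $q\in Q_v$, modulo periods. The gaps partition space, so $\int G=V$, while $\int1=m$.

Call $(v,q)$ \emph{bad} if the gap before $v$, the gap after $v$, or the next gap is less than $\frac34$. Otherwise call it \emph{good}. If $(v,q)$ is good and $v'$ is the successor, no other translate can cover points between those at $v$ and $v'$. Hence
\begin{align}\label{eq-gap}
G(v,q)\le1+\delta h(q-q_v)+\delta h(q_{v'}-q).
\end{align}

Fix $v$ and $(y,x)$, and let $\mu$ be the measure of the set of $u$ for which the pair is bad. Take a good $u$, with successor $v'$. The $u$-ranges of $v$ and $v'$ intersect in an interval that contains an endpoint of the range of $v$. At every good $\tilde u$ in this interval the successor is again $v'$, since otherwise $t_{v'}-t_v\ge\frac32$. There are such points $\tilde u$ within distance $\mu$ of that endpoint, up to an arbitrarily small error. Applying (\ref{eq-gap}) at these points and using (\ref{eq-h}), we get
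$$
G(v,q)=t_{v'}-t_v\le1+\delta+4\delta\mu .
$$
For bad $u$ we have $G\le1+2\delta$. So $\int(G-1-\delta)_+\,du\le5\delta\mu$.

Each gap below $\frac34$ makes three pairs bad, and it satisfies $1+\delta-G\ge\frac14$. Therefore
$$
\int(G-1-\delta)_+\le60\,\delta\int(1+\delta-G)_+ .
$$
Since $60\,\delta=0.3$, it follows that
\begin{align}\label{eq-stab}
m(1+\delta)-V=\int(1+\delta-G)\ge\frac12\int|G-1-\delta| .
\end{align}
This proves the first two assertions.

Finally, take periodic coverings whose densities tend to $1/(1+\delta)$. By (\ref{eq-stab}) and averaging, they can be translated so that $\sum_{|v|\le R}\int_{Q_v}|G-1-\delta|\,dq\to0$ for every $R$. In particular, in each bounded region their points are eventually at least $\frac1{10}$ apart. So a subsequence converges locally to a covering. The gaps converge over every $q$ that is generic for the limit, and by Fatou's lemma the limit is perfect.
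\end{proof}

A \emph{contact} now means a pair $v,v'$ with $v'-v=(1+\delta,z)$ and $z=(z_u,z_y,z_x)\in(-1,1)^{n+2}$. Let $Z$ be the projection of $Q\cap(Q+z)$ to the coordinates $(y,x)$. This box is symmetric about $\frac12(z_y,z_x)$. If $z_u\ne0$, put $s=z_u-\frac12\,\mathrm{sgn}\,z_u$.

\begin{lemma}\label{le-contact}
The translates at $v$ and $v'$ leave no gap over $Q_v\cap Q_{v'}$ if and only if
\begin{align}\label{eq-crit}
z_u\ne0\qquad\text{and}\qquad\{s\}\times Z\subset W .
\end{align}
In particular, (\ref{eq-crit}) holds for every contact of a perfect covering.
\end{lemma}

\begin{proof}
There is no gap if and only if $h(q)+h(z-q)\ge1$ on $Q\cap(Q+z)$. By concavity and the symmetry $q\mapsto z-q$, it suffices to check this at an end of the box where $|u|=\frac12$. There $h(q)=0$, so the condition reads $z-q\in W$. If $z_u=0$, this fails. Otherwise $z-q$ ranges over $\{s\}\times Z$.
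\end{proof}

\section{Coverings: the choice of the roof}\label{sec8}

Put $\varrho=4^{-n}$, $\theta=\frac1{10n}$, $\theta'=\theta\varrho^3$ and $\lambda(y,x)=\theta\sum_jy_j+\theta'x$. For $J\subset[n]$ let $\sigma^J\in\{\pm1\}^n$ be positive exactly on $J$, and set
$$
\xi_J=\frac1{\theta'}\Bigl(u-\frac\theta4\sum_j\sigma^J_j\Bigr),\qquad D_J=\sum_j\bigl(\half-\sigma_j^Jy_j\bigr).
$$
On $Q$ the affine function $D_J$ is non-negative, and it vanishes exactly when $y=\sigma^J/2$. Let $W$ be the set of $(u,y,x)\in Q$ with
\begin{align}\label{eq-W1}
|u-\lambda(y,x)|\le\frac{\theta n}4+\frac{\theta'}2
\end{align}
and, for all $J$,
\begin{align}\label{eq-W2}
\begin{split}
\frac{\alpha_J}2-L\bigl(\half-x\bigr)-CD_J\ &\le\ \xi_J\ \le\ \frac{x+\frac12}2+CD_J,\\
\frac{x-\frac12}2-CD_J\ &\le\ \xi_J\ \le\ \frac{\beta_J-1}2+L\bigl(x+\half\bigr)+CD_J .
\end{split}
\end{align}
Here $C$ is an integer so large that (\ref{eq-W2}) holds at all points of $Q$ with $D_J\ge\frac12$. By (\ref{eq-W1}), $|u|\le\frac14$ on $W$. All the data are rational and computable from $\cW$.

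\begin{propo}\label{pr-up3}
Every solution $\om$ gives a covering of density $1/(1+\delta)$, which is periodic if $\om$ is.
\end{propo}

\begin{proof}
Normalize $\om(0)=0$. For each $b\in\Gamma$ take all points with
$$
t=(1+\delta)\,b_0,\qquad y_j=b_j-\frac{b_0}2,\qquad x\equiv\om(b),\qquad u\equiv\frac{b_0+\lambda(y,x)}2\pmod1 .
$$
For each $b_0$ the footprints tile $\IR^{n+2}$, so the density is $1/(1+\delta)$. All coordinates are rational with bounded denominators, and the set is periodic if $\om$ is.

It remains to check (\ref{eq-crit}). A contact joins sites $b$ and $b+\gamma_J$. It has $z_y=\sigma^J/2$, and $z_x\in\{\tau,\tau-1\}$ for some $\tau\in I_J$. Moreover $s=\frac12\lambda(z_y,z_x)$, which is the value of $\lambda$ at the center of $Z$. The sides of $Z$ have length $\frac12$ in each $y_j$ and at most $1$ in $x$. This gives (\ref{eq-W1}) on $\{s\}\times Z$.

For $J'\ne J$ we have $D_{J'}\ge\frac12$ on $Z$. For $J$ itself, $\xi_J=z_x/2$. So either $\xi_J=\tau/2$ and $x\in[\tau-\frac12,\frac12]$, or $\xi_J=(\tau-1)/2$ and $x\in[-\frac12,\tau-\frac12]$. Since $L\alpha_J\ge\frac12$ and $L(1-\beta_J)\ge\frac12$, the four inequalities (\ref{eq-W2}) hold in both cases, even without the term $CD_J$.
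\end{proof}

For the converse, fix a perfect covering $K+\Lam$. For generic $p=(u,x)$ let $\Lam_p$ consist of those $v$ whose footprint meets $\{u\}\times\IR^n\times\{x\}$. Since no gap is zero,
\begin{align}\label{eq-unique}
v,v'\in\Lam_p,\quad t_v=t_{v'},\quad|y_v-y_{v'}|_\infty<1\qquad\Longrightarrow\qquad v=v' .
\end{align}

\begin{lemma}\label{le-type}
Every contact has a \emph{type} $J$, meaning that $|z_y-\sigma^J/2|_\infty\le\varrho$, and then $z_x\in I_J\pmod1$. For each $J$, every $v\in\Lam_p$ has exactly one contact of type $J$ above it in $\Lam_p$, and exactly one below it.
\end{lemma}

\begin{proof}
Let $l=(l_1,\dots,l_n)$ be the side lengths of $Z$ in the coordinates $y$. By (\ref{eq-crit}) and (\ref{eq-W1}), the oscillation of $\lambda$ on $Z$ is at most $\theta n/2+\theta'$. Hence
$$
\sum_j\bigl(l_j-\half\bigr)\le\varrho^3 .
$$

The contacts above $v$ in $\Lam_p$ partition $[-\frac12,\frac12]^n$ into boxes $Y$. Each side of such a box contains an endpoint of $[-\frac12,\frac12]$. So a generic line in direction $j$ meets at most two boxes, in lengths $\tau$ and $1-\tau$. We have
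$$
\tau\bigl(\tau-\half\bigr)+(1-\tau)\bigl(\half-\tau\bigr)=2\bigl(\tau-\half\bigr)^2 .
$$
Integrating over these lines and summing over $j$ gives
$$
2\sum_Y\mathrm{vol}(Y)\sum_j\bigl(l_j-\half\bigr)^2=\sum_Y\mathrm{vol}(Y)\sum_j\bigl(l_j-\half\bigr)\le\varrho^3 .
$$
Thus the boxes with $|l_j-\frac12|>\varrho$ for some $j$ have total volume at most $\varrho/2$. Each of the other boxes has volume at most $(\frac12+\varrho)^n$. As $n\ge5$, we have $(2^n-1)(\frac12+\varrho)^n\le1-\varrho$, so there are at least $2^n$ of them.

Every box contains a corner of the cube, and different boxes contain different corners. So there are exactly $2^n$ boxes, one at each corner, and all have $|l_j-\frac12|\le\varrho$. Every contact lies in some $\Lam_p$, so every contact has a type. The contacts below $v$ also partition the cube, and so there is one of each type.

For a contact of type $J$, the box $Z$ contains points with $y=\sigma^J/2$, where $D_J=0$. If $z_x\ge0$, apply the first line of (\ref{eq-W2}) at $x=\frac12$ and at $x=z_x-\frac12$. This gives $z_x\ge\alpha_J$. If $z_x\le0$, the second line at $x=z_x+\frac12$ and at $x=-\frac12$ gives $z_x\le\beta_J-1$.

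In particular $z_x\ne0$. So a generic line in direction $x$ through the contact, with $y$ close to $\sigma^J/2$, meets a second contact above $v$. It has the same type, and the two values of $z_x$ are $\tau$ and $\tau-1$ for some $\tau\in(0,1)$. The two bounds now give $\tau\in I_J$.
\end{proof}

\begin{propo}\label{pr-extract}
A perfect covering gives a solution, which is periodic if the covering is.
\end{propo}

\begin{proof}
Let $f_J^p$ be the bijection of $\Lam_p$ that sends a point to its contact of type $J$ above. We have $(2n+2)\varrho<1$. So by (\ref{eq-rel}) and (\ref{eq-unique}), these maps define an action of $\Gamma$ on $\Lam_p$. By Lemma \ref{le-type}, for every $v\in\Lam_p$ the map
$$
\om_{v,p}(b)=x_{b\cdot v}-x_v\pmod1
$$
is a solution. We show that it does not depend on $p$.

Let $p,p'$ be generic and differ in one coordinate only, by less than $\frac1{2L}$. Suppose that $v\in\Lam_p$ and $v'\in\Lam_{p'}$ have the same height and $|y_v-y_{v'}|_\infty\le\frac14$. We claim that
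\begin{align}\label{eq-cross}
x_v\equiv x_{v'}\pmod1\qquad\text{and}\qquad|y_v-y_{v'}|_\infty\le2\varrho .
\end{align}
Assume $v\ne v'$. By (\ref{eq-unique}) we have $v\notin\Lam_{p'}$, so a facet of $Q_v$ lies between $p$ and $p'$. Let $v^*=f^p_\emptyset(v)$. The contact $v,v^*$ has $\frac14\le|z_u|\le\frac34$ by (\ref{eq-crit}), and $z_x\equiv\frac1{2L}$ by Lemma \ref{le-type}. So no facet of $Q_{v^*}$ lies between $p$ and $p'$, and $v^*\in\Lam_{p'}$. Then $v',v^*$ is also a contact of type $\emptyset$, and (\ref{eq-cross}) follows.

By (\ref{eq-cross}), the images of $v$ and $v'$ under $(f_J^p)^{\pm1}$ and $(f_J^{p'})^{\pm1}$ have $y$-distance at most $4\varrho\le\frac14$. So the claim applies to them again. Starting with $v=v'$, induction on the word length gives $\om_{v,p}=\om_{v,p'}$. Any two generic $p$ with $v\in\Lam_p$ are joined by finitely many such steps. Thus $\om_v=\om_{v,p}$ depends on $v$ only.

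If $\Lam$ is periodic, there are only finitely many maps $\om_v$. Since $\om_v(\cdot+b)-\om_v(b)=\om_{b\cdot v}$, the increments of $\om_v$ have finitely many translates. So $\om_v$ is periodic.
\end{proof}

\begin{proof}[ of Theorem \ref{th3}]
Note that $1/(1+\delta)=\frac{200}{201}$. The lower bound is Proposition \ref{pr-low3}. If $\cW$ tiles, or tiles periodically, Propositions \ref{pr-phase} and \ref{pr-up3} give a covering, respectively a periodic covering, of density $\frac{200}{201}$.

Conversely, suppose that $\vartheta(K)=\frac{200}{201}$, or that this value is attained by a periodic covering. Proposition \ref{pr-low3} gives a perfect covering, periodic in the second case. Propositions \ref{pr-extract} and \ref{pr-phase} turn it into a tiling by $\cW$, again periodic in the second case.

The set of Jeandel and Rao allows every $d=n+3\ge25$, and undecidability follows from Berger's theorem.
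\end{proof}

\end{document}
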